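\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\P{\mathbf{P}}
\def\B{\mathcal{B}}
\def\M{\mathcal{M}}
\def\Y{\mathcal{Y}}
\def\eps{\varepsilon}
\def\db{\bar\partial}
\def\dist{\mathrm{dist}}
\def\mdim{\mathrm{mdim}\,}
\def\Ima{\mathrm{Im}\,}
\title{Gluing Brody curves, and Tsukamoto's conjecture on elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
A {\em Brody curve} is a holomorphic map $\C\to\P^n$ whose spherical
derivative is at most $1$. We prove that such curves can be cut along
any set and glued together with an arbitrarily small loss in this bound.
We deduce that elliptic curves approach the largest growth possible for
Brody curves, as Tsukamoto conjectured in 2007. In terms of this largest
growth, we find the asymptotics of the least Lipschitz constant of a
holomorphic map of large degree from a compact Riemann surface to $\P^n$,
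and the exact growth and mean dimension of Brody curves omitting
hyperplanes.
\end{abstract}

\noindent
{\bf Introduction}
\vspace{.1in}

Let $f=(f_0,\ldots,f_n)$ be a holomorphic curve in $\P^n$. Its spherical
derivative is given by
$$\|f'\|^2=\|f\|^{-4}\sum_{i<j}|f_i'f_j-f_if_j'|^2,\qquad
\|f\|^2=\sum_j|f_j|^2.$$
This is the norm of the derivative in the Fubini--Study metric for which
lines have area $\pi$. We call $f:\C\to\P^n$ a Brody curve if
$\|f'\|\le1$, and an elliptic curve if it has a lattice of periods.
Brody curves form a compact space $\B_n$, on which $\C$ acts by
translations.

The integral of $\|f'\|^2$ over a set is called the energy of $f$ on this
set. The largest density of energy is
$$\rho_n=\lim_{t\to\infty}A_n(t)=\inf_{t>0}A_n(t),\qquad
A_n(t)=\max_{f\in\B_n}\frac1{t^2}\int_{[0,t]^2}\|f'\|^2dm,$$
where $dm$ is the area element. The limit equals the infimum because a
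large square can be covered by small ones. Thus the Nevanlinna
characteristic of a Brody curve satisfies
$$T(r,f)=\int_0^r\frac{dt}{\pi t}\int_{|z|\le t}\|f'\|^2dm
\le\left(\frac{\rho_n}2+o(1)\right)r^2.$$
It is known that $0<\rho_n<1$ \cite{T0}. Gromov \cite{Gr} asked for the
mean dimension of $\B_n$, and the answer of Matsuo and Tsukamoto
\cite{MT,T2} is
\begin{equation}\label{mdim}
\mdim\B_n=\frac2\pi(n+1)\rho_n.
\end{equation}
(In those papers lines have area $1$. This removes the factor $1/\pi$ and
does not change $\rho_n$; see also \cite[\S2.2]{T2}.)

The standard examples of quadratic growth come from elliptic functions
\cite{Er,T1}. Tsukamoto conjectured, for $n=1$, that the supremum of
$\limsup T(r,f)/r^2$ over all Brody curves is the same as over the
elliptic ones \cite[Conjecture 1.4]{T1}. The proof of (\ref{mdim})
avoids this question by deforming non-periodic curves. To make a given
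curve periodic one has to cut it, and the difficulty is to keep the
derivative under control along the cut. Our main result says that this is
always possible. We write $E_r$ for the open $r$-neighborhood of a set $E$.
\vspace{.1in}

\noindent
{\bf Theorem 1.} {\em For every $n\ge1$ and $\eps>0$ there is $L>0$ with
the following property. Let $E\subset\C$ be any non-empty set, and let
$f:E_L\to\P^n$ be holomorphic with $\|f'\|\le1$. Then there is a
holomorphic curve $g:\C\to\P^n$ such that
$$\|g'\|\le1+\eps\quad\mbox{on }\C,\qquad
\dist(f,g)\le\eps\quad\mbox{on }E.$$
If the translates of $E_L$ by a lattice $\Lambda$ are disjoint, then $g$
can be chosen $\Lambda$-periodic.}
\vspace{.1in}

The restrictions of $f$ to different components of $E_L$ need not be
related. So any number of pieces of Brody curves can be joined into one
curve, across gaps whose width does not depend on the size of the pieces.
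The same construction works on compact surfaces.
\vspace{.1in}

\noindent
{\bf Theorem 2.} {\em Let $S$ be a compact Riemann surface with a smooth
conformal metric of area $a$. Let $\lambda_d$ be the infimum of
$\max_S\|f'\|$ over holomorphic maps $f:S\to\P^n$ of degree $d$. Then}
$$\lambda_d\sim\sqrt{\frac{\pi d}{\rho_na}},\qquad d\to\infty.$$

In particular, the least spherical Lipschitz constant of a rational
function of degree $d$ is asymptotic to $\sqrt{d/\rho_1}$. The order of
magnitude $\sqrt d$ was found by Barrett and Eremenko \cite{BE}.

For an elliptic curve $h$, let $\rho(h)$ be the mean value of $\|h'\|^2$,
so that $T(r,h)\sim\rho(h)r^2/2$. Let $\B_n(\Lambda)$ be the set of
$\Lambda$-periodic Brody curves.
\vspace{.1in}

\noindent
{\bf Corollary 1.} {\em Tsukamoto's conjecture holds in every dimension:
$\rho_n$ is the supremum of $\rho(h)$ over elliptic Brody curves.
Moreover, for every lattice $\Lambda$,}
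$$\mdim\B_n=\lim_{N\to\infty}
\frac{\dim\B_n(N\Lambda)}{\mathrm{area}(\C/N\Lambda)}.$$

The right side is Gromov's residual dimension; see \cite[\S1.3]{T1}.
Tsukamoto \cite{T3} has compared the ergodic theory of $\B_n$ with that
of Axiom~A diffeomorphisms. Theorem 1 plays the role of the specification
property, and has the consequences familiar from that theory \cite{Si}.
\vspace{.1in}

\noindent
{\bf Corollary 2.} {\em Elliptic curves are dense in $\B_n$, and the
action of $\C$ is topologically mixing. Every invariant probability
measure on $\B_n$ is a weak limit of invariant measures carried by orbits
of elliptic curves.}
\vspace{.1in}

Eremenko \cite{Er}, extending a theorem of Clunie and Hayman \cite{CH},
proved that Brody curves omitting $n$ hyperplanes in general position
have $T(r,f)=O(r)$ and form a space of mean dimension zero. He showed
that quadratic growth occurs for $n-1$ hyperplanes, and da Costa \cite{Co}
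proved that the mean dimension is positive for the complement of a line
in $\P^2$. We obtain the exact answer for all smaller numbers of
hyperplanes.
\vspace{.1in}

\noindent
{\bf Theorem 3.} {\em Let $\M\subset\B_n$ be the set of curves omitting
$k$ given hyperplanes in general position, $1\le k\le n-1$, and put
$m=n-k$. Then}
$$\sup_{f\in\M}\limsup_{r\to\infty}\frac{T(r,f)}{r^2}=\frac{\rho_m}2,
\qquad\mdim\M=\frac2\pi(m+1)\rho_m.$$

We do not determine the numbers $\rho_n$. In particular, we do not know
whether the lower bound $\rho_1\ge0.6150\ldots$ of \cite[\S1.2]{T1} is
exact.

The main step is Lemma 1. It gives an almost conformal change of variable
which almost does not increase distances and yet contracts strongly along
the cut. For this the cut is made to resemble a snowflake curve, by
repeated corrugation in the manner of Nash \cite{Na}. After this change of
variable any smooth interpolation across the cut is almost holomorphic.
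To correct it we use two known ideas: inserting rational curves where a
map is nearly constant \cite{MT}, and estimating solutions of the
$\db$-equation by the maximum principle \cite[\S4]{T1}. Rational curves
are also inserted in Gournay's Runge theorem \cite{Go}, which does not
preserve a bound for the derivative.
\vspace{.2in}

\noindent
{\bf Preliminaries}
\vspace{.1in}

For a smooth map $G$ from a surface with a conformal metric to $\C$ or
$\P^n$, let $\|dG\|$ be the operator norm of the differential. Let
$|\partial G|$ and $|\db G|$ be the norms of its complex linear and
antilinear parts, so $\|dG\|\le|\partial G|+|\db G|$. The pull-back of the
Fubini--Study form has density
$$\kappa_G=|\partial G|^2-|\db G|^2,$$
and on a compact surface $\pi\deg G=\int\kappa_G$. We denote the covariant
second derivative by $\nabla dG$, and fix a point $o\in\P^n$.
\vspace{.1in}

\noindent
{\bf Lemma 1.} {\em For every $\eta\in(0,1)$ there are $\delta>0$ and
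$B>0$ with the following property. Let $\Gamma$ be a closed subset of the
grid $\{x+iy:x\in\Z\mbox{ or }y\in\Z\}$. Then there is a smooth
diffeomorphism $\phi$ of $\C$, equal to the identity outside
$\Gamma_{1/4}$, such that
$$\|d\phi\|\le1+\eta,\qquad|\db\phi|\le\eta,\qquad\|d^2\phi\|\le B$$
everywhere, and $\|d\phi(z)\|\le\eta$ whenever $\phi(z)\in\Gamma_\delta$.}
\vspace{.1in}

{\em Proof.} We construct the inverse map. Let $\tau>0$ be small; the
constants in $O(\tau)$ below are absolute. Put
$$h(w)=i\tau\sin w-\frac{\tau^2}8\sin2w.$$
For real $x$ we have
$$|1+h'(x)|^2=\Big(1-\frac{\tau^2}4\cos2x\Big)^2+\tau^2\cos^2x
\ge1+\frac{\tau^2}2.$$
By periodicity there are $q>1$ and $c\in(0,1/4)$, depending on $\tau$,
such that $|1+h'(w)|\ge q$ for $|\Ima w|\le c$.

Let $\Gamma'$ and $\Gamma''$ be the parts of $\Gamma$ on the horizontal and
on the vertical lines. For $0<t\le1/4$ take a smooth function
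$\chi_t:\C\to[0,1]$, equal to $1$ on $\Gamma'_{t/2}$ and supported in
$\Gamma'_t$, with derivatives of orders $j=1,2$ bounded by $O(t^{-j})$.
Define
$$F_t(w)=w+t\chi_t(w)\,h\Big(\frac{w-ip}t\Big),$$
where $p$ is the integer nearest to $\Ima w$. Then $dF_t=I+O(\tau)$, so
$F_t$ is a diffeomorphism of $\C$. It moves points by $O(\tau t)$. It is
the identity outside $\Gamma'_t$, and hence maps $\Gamma'_t$ onto itself.
On $\Gamma'_{ct}$ it is holomorphic and $|F_t'|\ge q$.

Fix $l$ with $q^l\ge2/\eta$, put $t_j=c^jt_0$ with $t_0=1/4$, and let
$$\Psi_1=F_{t_0}\circ F_{t_1}\circ\cdots\circ F_{t_l}.$$
For $w\in\Gamma'_{t_0}$, let $j\le l$ be the largest index with
$w\in\Gamma'_{t_j}$. The maps $F_{t_l},\ldots,F_{t_{j+1}}$ are the identity
near $w$. The map $F_{t_j}$ sends $w$ into
$\Gamma'_{t_j}=\Gamma'_{ct_{j-1}}$. There $F_{t_{j-1}}$ is conformal and
expands by at least $q$, and it sends our point into $\Gamma'_{t_{j-1}}$,
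where the same is true of $F_{t_{j-2}}$, and so on. Thus at most one factor
fails to be conformal, and
\begin{equation}\label{alpha}
d\Psi_1(w)=\alpha\cdot(I+O(\tau)),\qquad\alpha=\alpha(w)\in\C,
\end{equation}
with $|\alpha|\ge q^j$. In particular (\ref{alpha}) holds with
$|\alpha|\ge1$ everywhere, and with $|\alpha|\ge q^l$ on $\Gamma'_{t_l}$.

Construct $\Psi_2$ in the same way for the vertical set $\Gamma''$,
starting from the scale $t_l/2$ in place of $t_0$. For small $\tau$ it
moves points by less than $t_l/2$. Put $\Psi=\Psi_1\circ\Psi_2$ and
$\delta=c^lt_l/2$. Then $d\Psi$ has the form (\ref{alpha}) with
$|\alpha|\ge1$ everywhere. Also $|\alpha|\ge q^l$ on $\Gamma_\delta$: on
$\Gamma''_\delta$ this factor comes from $\Psi_2$, and on $\Gamma'_\delta$
it comes from $\Psi_1$, because
$\Psi_2(\Gamma'_\delta)\subset\Gamma'_{t_l}$.

The inverse $\phi=\Psi^{-1}$ has differential $(I+O(\tau))\alpha^{-1}$. This
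gives the estimates for the first derivatives when $\tau$ is small in terms
of $\eta$. The second derivatives are bounded in terms of $\tau$ and $l$.
\hfill$\Box$
\vspace{.1in}

\noindent
{\bf Lemma 2.} {\em There is $C_0=C_0(n)$ such that the following holds
for every $\eta\in(0,1)$ and every integer $M\ge M_0(n,\eta)$. If
$f:E_{10M}\to\P^n$ is holomorphic and $\|f'\|\le1$, then there is a smooth
map $G:\C\to\P^n$, equal to $f$ on $E_{2M}$ and to $o$ outside $E_{6M}$,
such that}
\begin{equation}\label{almost}
\|dG\|\le1+\eta,\qquad|\db G|\le\eta,\qquad\|\nabla dG\|\le C_0.
\end{equation}

{\em Proof.} Let $\Omega$ be the union of the closed squares of the grid of
mesh $M$ that meet $E_{3M}$, and let $\Gamma=\partial\Omega$. Then
$\Omega\subset E_{5M}$, and $\Gamma$ does not meet $E_{3M}$.

We first extend $f$ crudely, using the grid of mesh $1$. Put $F_0=f$ on
$\Omega$. Put $F_0=o$ on the closed unit squares disjoint from $\Omega$ and
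at all vertices outside $\Omega$. On the remaining edges use shortest
geodesics. Since $\P^n$ is compact and simply connected, the resulting
loops can be filled in over the remaining unit squares with a Lipschitz
constant depending only on $n$. All these squares lie in $\Gamma_2$.

Embed $\P^n$ in a Euclidean space and mollify $F_0$ at a small fixed scale.
Interpolate by a cutoff function between the mollified map on $\Gamma_3$
and $F_0$ outside $\Gamma_4$, and project back to $\P^n$. Outside
$\Gamma_2$ the second derivatives of $F_0$ are bounded by Cauchy's
estimates. We obtain a smooth map $F$ with
$\|dF\|,\|\nabla dF\|\le C_1$, where $C_1=C_1(n)\ge1$, which equals $f$ on
$\Omega\setminus\Gamma_4$ and $o$ outside $\Omega\cup\Gamma_4$.

Apply Lemma 1 to the set $\Gamma/M$ with $\eta/C_1$ in place of $\eta$, and
suppose that $M>\max(16,5/\delta,B)$. Put
$$G(z)=F\big(M\phi(z/M)\big).$$
If $M\phi(z/M)\in\Gamma_5$, then $\|dG(z)\|\le\eta$. Otherwise $F$ is
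holomorphic near this point with $\|F'\|\le1$, so $\|dG(z)\|\le1+\eta$ and
$|\db G(z)|\le\eta$. Furthermore $\|\nabla dG\|\le4C_1+C_1B/M\le5C_1$.
Finally, $G=F$ outside $\Gamma_{M/4}$. \hfill$\Box$
\vspace{.1in}

In the next lemma, $S$ is the Euclidean plane or a compact Riemann surface
with a smooth conformal metric. We call $S$ {\em $R$-flat} if each point is
the center of a conformal chart $\{|z|<100R\}$ in which the metric is
$e^\gamma|dz|$, with $\gamma$ and its derivatives up to order two bounded
by $R^{-8}$.

Given a closed set $Z\subset S$, we fix a maximal subset
$\mathcal P\subset Z$ whose points are at distances at least $8R$ from one
another. A point $p\in\mathcal P$ is {\em slow} for a map $G$ if
$\|dG\|\le1/(100R)$ on the ball $B(p,3R)$.
\vspace{.1in}

\noindent
{\bf Lemma 3.} {\em Let $\eps>0$ and $R\ge R_0(n,C_0,\eps)$. Let $S$ be
$R$-flat, and let $G:S\to\P^n$ be a smooth map satisfying
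$(\ref{almost})$ with $\eta=R^{-8}$. Suppose that outside $Z$ the map $G$
is holomorphic and the metric is flat. Then there is a holomorphic map
$g:S\to\P^n$ such that $\|g'\|\le1+\eps$ everywhere and
$\dist(g,G)\le\eps$ outside $Z_{3R}$.

If $S$ is compact and there are $s$ slow points, then $\deg g$ can be any
integer between $\deg G+7s$ and $\deg G+8s$.}
\vspace{.1in}

{\em Proof.} Positive constants $c,C$ depend only on $n$ and $C_0$, and $R$
is large.

{\em Step 1: inserting rational curves.} Let $p$ be slow, and let $z$ be
the chart at $p$. After a unitary transformation, $G(p)=(1,0,\ldots,0)$,
and on $B(p,3R)$ we may regard $G$ as a map to $\C^n$ with $|G|<0.04$.
Choose $\nu=7$ or $8$, and a fixed smooth cutoff $\chi$ equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$. On this ball replace $G$ by
$$\widetilde G=G+\big(\chi(|z|/R)\,(100/z)^\nu,0,\ldots,0\big).$$
The map $(w,\zeta)\mapsto w+(\zeta,0,\ldots,0)$ extends holomorphically to
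a map $\C^n\times\P^1\to\P^n$. For $|w|<0.04$ its derivative in $\zeta$ has
norm between $1/2$ and $2$. The spherical derivative of $(100/z)^\nu$ is at
most $0.08$, and equals $\nu/200$ for $|z|=100$. Hence $\widetilde G$ is
smooth, $\|d\widetilde G\|\le1/2$ on the ball, and $\|d\widetilde G\|\ge c$
on the circle $|z|=100$. The cutoff contributes $O(R^{-8})$ to
$\db\widetilde G$, and the degree increases by $\nu$.

Do this at every slow point; the balls are disjoint. The resulting map
equals $G$ outside $Z'=Z_{3R}$ and satisfies
$$\|d\widetilde G\|\le1+R^{-8},\qquad|\db\widetilde G|\le CR^{-8},\qquad
\|\nabla d\widetilde G\|\le C.$$
For every $p\in\mathcal P$, slow or not, there is now a point
$q_p\in B(p,3R)$ with $\|d\widetilde G(q_p)\|\ge1/(100R)$. Put
$b=2\kappa_{\widetilde G}+K$, where $K$ is the Gauss curvature of $S$. Let
$D_p$ be the coordinate disc of radius $c/R$ about $q_p$, with $c$ small.
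The bounds above give
\begin{equation}\label{b}
b\ge cR^{-2}\ \mbox{on each }D_p,\qquad b\ge-CR^{-8}\ \mbox{on }S,\qquad
b\ge0\ \mbox{outside }Z'.
\end{equation}

{\em Step 2: a barrier.} We construct a smooth function $W$ with
\begin{equation}\label{W}
0<W\le CR^6,\qquad-\Delta W+bW\ge\mathbf 1_{Z'},
\end{equation}
where $\Delta$ is the Laplace--Beltrami operator.

In the chart at $q_p$ take a smooth radial function $\beta_2$ with values
in $[0,1]$, equal to $1$ for $|z|\le15R$ and to $0$ for $|z|\ge16R$. Take a
smooth radial function $\beta_1$ with the same integral, supported in
$D_p$, with $0\le\beta_1\le CR^4$. Let $\psi_p$ be the logarithmic
potential with Euclidean Laplacian $\beta_1-\beta_2$. It vanishes for
$|z|\ge16R$, and $|\psi_p|\le CR^2\log R$.

The supports of the $\psi_p$ have bounded overlap, and every point of $Z'$
is within distance $14R$ of some $q_p$. So for fixed $C_2>0$ and large $R$
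the function $W=C_2R^6+4\sum_p\psi_p$ satisfies
$$\tfrac12C_2R^6\le W\le2C_2R^6,\qquad
-\Delta W\ge2\cdot\mathbf 1_{Z'}-CR^4\,\mathbf 1_{\bigcup D_p}.$$
By (\ref{b}) we can choose $C_2$ so that $bW$ compensates the last term on
each $D_p$. Then, for large $R$, we have $bW\ge-1$ on $Z'$ and $bW\ge0$
elsewhere. This proves (\ref{W}).

{\em Step 3: the $\db$-equation.} Let $\mathcal L=\widetilde G^*O(1)$, with
the pulled-back metric and connection $\nabla$. We write $\db$ for the
$(0,1)$-part of $\nabla$. The homogeneous coordinates give a section
$\sigma$ of $\mathcal L^{\oplus(n+1)}$ with
$$\widetilde G=[\sigma],\qquad|\sigma|=1,\qquad
\|\nabla\sigma\|=\|d\widetilde G\|.$$
The form $\theta=\db\sigma$ satisfies $|\theta|\le CR^{-8}$ and vanishes
outside $Z'$. The curvature of $\mathcal L$ has density
$2\kappa_{\widetilde G}$. Hence the Weitzenb\"ock formula for $(0,1)$-forms
with values in $\mathcal L^{\oplus(n+1)}$ reads
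$$2\db\db^*=\nabla^*\nabla+b.$$

For $0<t<1$ consider the equation
\begin{equation}\label{xi}
(\nabla^*\nabla+b+t)\xi=2\theta
\end{equation}
on $S$ if $S$ is compact, and on the disc $|z|<1/t$ with zero boundary
values if $S=\C$. Wherever $\xi\ne0$, Kato's inequality gives
$\Delta|\xi|\ge(b+t)|\xi|-2|\theta|$. Suppose that $\mu=\max|\xi|/W$ is
positive. At a point where it is attained, $\Delta(\mu W-|\xi|)\ge0$, so by
(\ref{W})
$$t\mu W+\mu\mathbf 1_{Z'}\le2|\theta|.$$
This point therefore lies in $Z'$, and $\mu\le2\sup|\theta|$. The same
argument shows that the homogeneous problem has only the zero solution. By
the Fredholm alternative (\ref{xi}) has a solution, and
$|\xi|\le2W\sup|\theta|\le CR^{-2}$.

On discs of a small fixed radius, $\mathcal L$ has unitary frames in which
the connection form is bounded in $C^1$ and $\sigma$ is bounded in $C^2$,
uniformly. Interior $W^{2,4}$ estimates for (\ref{xi}) thus bound $\xi$ in
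$C^{1,1/2}$ by $CR^{-2}$. Letting $t\to0$ along a subsequence, we obtain a
solution of $\db\db^*\xi=\theta$ on $S$ with the same bounds. Then
$u=\db^*\xi$ satisfies
$$\db(\sigma-u)=0,\qquad|u|\le CR^{-2}.$$

Interior estimates for this first order equation bound $\sigma-u$, and
hence $u$, in $C^{1,1/2}$. By interpolation, $\sup\|\nabla u\|\to0$ as
$R\to\infty$, uniformly in $S$ and $G$. The map $g=[\sigma-u]$ is
holomorphic and homotopic to $\widetilde G$. It satisfies
$\dist(g,\widetilde G)\le CR^{-2}$ and
$$\|g'\|\le\frac{\|\nabla\sigma\|+\|\nabla u\|}{1-|u|}\le1+\eps$$
for large $R$. The statement about the degree follows from the free choice
of $\nu$ at each slow point. \hfill$\Box$
\vspace{.2in}

\noindent
{\bf Proof of Theorem 1}
\vspace{.1in}

Take $R$ from Lemma 3, and then $M\ge100R$ from Lemma 2 with
$\eta=R^{-8}$. Put $L=10M$. Lemma 2 gives a map $G$, to which we apply
Lemma 3 with $S=\C$ and $Z=\C\setminus E_{2M}$. Since $Z_{3R}$ does not
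meet $E$, the resulting curve has the required properties.

Suppose that the translates of $E_L$ by $\Lambda$ are disjoint. Then $E_L$
embeds in the torus $S=\C/\Lambda$. This torus is $R$-flat, because $E_L$
contains a disc of radius $L$. Extend $G|_{E_L}$ to $S$ by the constant
$o$, and apply Lemma 3 with $Z=S\setminus E_{2M}$. \hfill$\Box$
\vspace{.2in}

\noindent
{\bf Proof of Theorem 2}
\vspace{.1in}

Let $S_\lambda$ be the surface $S$ with all lengths multiplied by
$\lambda$. For each $R$ it is $R$-flat when $\lambda$ is large. Fix
$\eps\in(0,\rho_n/2)$.

Choose $t$ so large that the energy of every Brody curve on a disc of
radius $t$ is at most $(\rho_n+\eps)\pi t^2$. For large $\lambda$, every
holomorphic map $f:S_\lambda\to\P^n$ with $\|f'\|\le1$ has energy at most
$(\rho_n+2\eps)\pi t^2$ on every ball of radius $t$. Indeed, a sequence of
counterexamples with $\lambda\to\infty$ would have a subsequence converging
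in charts to a Brody curve. Integrating over the center of the ball, we get
$$\pi\deg f\le(\rho_n+2\eps+o(1))a\lambda^2.$$
Since $a\lambda_d^2\ge\pi d$ tends to infinity, it follows that
$\liminf a\lambda_d^2/(\pi d)\ge1/\rho_n$.

For the opposite inequality, take a large $R$ for which Lemma 3 applies
with $2C_0$ in place of $C_0$. Take $M$ from Lemma 2 with
$\eta=R^{-8}/2$, and then $t$ much larger than $M$. As $A_n(t)\ge\rho_n$,
some Brody curve has energy at least $\rho_nt^2$ on $E=[0,t]^2$. Lemma 2
gives a map $G$ that equals $o$ near the boundary of the concentric square
$Q$ of side $t_1=t+14M$. Its degree $d_0$ on $Q$ satisfies
$$\pi d_0=\int_Q\kappa_G\,dm\ge\rho_nt^2-\eta^2t_1^2\ge(\rho_n-\eps)t_1^2.$$
Given a large integer $d$, define $\lambda$ by
\begin{equation}\label{lambda}
\pi d=(\rho_n-\eps)(1-\eps)a\lambda^2.
\end{equation}

Cover all but a small part of $S$ by finitely many disjoint closed
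coordinate squares, on each of which the conformal factor is nearly
constant. Their complement is a non-empty open set $O$, independent of $d$.
For large $d$, subdivision of these squares gives
$$J\ge(1-\eps)a\lambda^2/t_1^2$$
conformal copies of $Q$ in $S_\lambda$ with disjoint interiors. The metrics
on these copies are as $C^1$-close to the Euclidean one as we wish. For
$0\le j\le J$, let $G_j$ equal $G$ on the first $j$ copies and $o$
elsewhere. These maps satisfy the hypotheses of Lemma 3 with
$Z=S_\lambda$.

Use the same set $\mathcal P$ for all $j$. Let $s_j$ be the number of slow
points for $G_j$, and put $N_j=jd_0+7s_j$. There are at most
$a\lambda^2/R^2$ points in $\mathcal P$, so $N_0<d$ if $R$ was chosen large
enough. Also $N_J\ge Jd_0\ge d$. The differences $|N_{j+1}-N_j|$ are bounded
independently of $d$, because one copy of $Q$ meets a bounded number of the
balls $B(p,3R)$. Finally, $\min_js_j\to\infty$ as $d\to\infty$, since all
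$G_j$ are constant on $O$.

For large $d$, the last index $j$ with $N_j<d$ therefore satisfies
$d\le N_j+s_j$. Lemma 3 gives a holomorphic map of degree exactly $d$ with
$\|g'\|\le1+\eps$ on $S_\lambda$. Thus $\lambda_d\le(1+\eps)\lambda$. As
$\eps$ is arbitrary, (\ref{lambda}) gives
$\limsup a\lambda_d^2/(\pi d)\le1/\rho_n$. \hfill$\Box$
\vspace{.2in}

\noindent
{\bf Proof of the corollaries}
\vspace{.1in}

Apply Theorem 2 to $S=\C/\Lambda$, of area $a$. It shows that curves in
$\B_n(N\Lambda)$ have degree at most $(\rho_n+o(1))aN^2/\pi$ on
$\C/N\Lambda$. It also gives curves $h\in\B_n(N\Lambda)$ with
$\max\|h'\|<1$ and degree $(\rho_n-o(1))aN^2/\pi$. For these curves
$\rho(h)\to\rho_n$.

By Riemann--Roch, the maps of degree $d\ge2$ from a torus to $\P^n$ form a
complex manifold of dimension $(n+1)d$. The condition $\max\|h'\|<1$ is
open. Hence
$$\dim\B_n(N\Lambda)=\frac2\pi(n+1)(\rho_n+o(1))aN^2,$$
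and Corollary 1 follows from (\ref{mdim}).

For Corollary 2, let $g$ be given by Theorem 1 and put
$\tilde g(z)=g(z/(1+\eps))$. This is a Brody curve. If $E$ contains the
disc of radius $r$ about a point $w$, then
\begin{equation}\label{close}
\dist\big(\tilde g((1+\eps)w+z),f(w+z)\big)\le\eps(1+r),\qquad|z|<r.
\end{equation}
Taking for $E$ one disc, and using the periodic form of the theorem, we get
the density of elliptic curves. Taking two discs at any sufficiently large
distance, with arbitrary Brody curves on them, we get mixing.

Now let $\mu$ be an invariant probability measure, and let $\Phi$ be a
continuous map from $\B_n$ to a Euclidean space. Choose $r$ large and then
$\eps$ small, so that two Brody curves within $\eps(1+r)$ of each other on
$|z|<r$ have close values of $\Phi$. Take $t$ much larger than $L+r$. By
invariance of $\mu$ and the law of large numbers, there are Brody curves
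$f_1,\ldots,f_{N^2}$ for which
$$\frac1{N^2t^2}\sum_j\int_{[0,t]^2}\Phi(f_j(\cdot+w))\,dm_w$$
is as close to $\int\Phi\,d\mu$ as we wish. Let $E$ be an $N\times N$ array
of squares of side $t$, separated by gaps of width $2L$, and put a
translate of $f_j$ near the $j$-th square. Apply Theorem 1 with the square
lattice of side $N(t+2L)$. By (\ref{close}), the mean value of $\Phi$ on
the orbit of $\tilde g$ is close to $\int\Phi\,d\mu$. \hfill$\Box$
\vspace{.2in}

\noindent
{\bf Upper estimates in Theorem 3}
\vspace{.1in}

We recall the definition of mean dimension. Let $\dist_t$ be the uniform
distance between curves on $[0,t]^2$. An {\em $\eps$-embedding} is a
continuous map whose fibers have diameter at most $\eps$. For an invariant
set $\M\subset\B_n$, let $D(\M,\eps,t)$ be the least dimension of a
polyhedron that receives an $\eps$-embedding of $(\M,\dist_t)$. Then
$$\mdim\M=\lim_{\eps\to0}\lim_{t\to\infty}t^{-2}D(\M,\eps,t).$$

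Let the omitted hyperplanes be defined by linear forms
$\ell_1,\ldots,\ell_k$ of norm $1$. Their intersection is isometric to
$\P^m$. Let $\Y\subset\B_n$ be the union of the corresponding copy of
$\B_m$ and the set of constant curves. The next lemma uses the scaling
argument of \cite{Er}; compare also \cite{CD}.
\vspace{.1in}

\noindent
{\bf Lemma 4.} {\em Let $t>0$, and let $U$ be an open neighborhood of $\Y$
in $\B_n$. For $f\in\M$, the number of points $w\in t(\Z+i\Z)$ with
$|w|\le r$ and $f(\cdot+w)\notin U$ is $o(r^2)$, uniformly in $f$.}
\vspace{.1in}

{\em Proof.} Put $v_j=\log(\|f\|/|\ell_j(f)|)$. A Brody curve outside $\Y$
has energy greater than $1/C$ on $[0,t]^2\cap\{v_j<C\}$ for some $j$ and
$C$. This is an open condition, so one $C$ serves for the whole compact set
$\B_n\setminus U$. It is therefore enough to show, for each $v=v_j$, that
the energy of $f\in\M$ on $\{|z|\le2r,\ v<C\}$ is uniformly $o(r^2)$.

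Consider any sequence of curves and radii $r\to\infty$ for which this set
contains a point $z_0$, and put $V_r(z)=r^{-2}v(z_0+rz)$. Since the
hyperplane is omitted, $\Delta v=2\|f'\|^2$. Thus
$$V_r\ge0,\qquad0\le\Delta V_r\le2,\qquad V_r(0)\to0.$$
By Harnack's inequality and interior estimates, a subsequence converges
locally uniformly to some $V\in W^{2,4}_{\rm loc}$, and
$\Delta V_r\to\Delta V$ in the weak-$*$ topology of $L^\infty$. For each
$\eps>0$, the rescaled sets eventually lie in $\{|z|\le4,\ V\le\eps\}$. So
the upper limit of the energy divided by $r^2$ is at most the integral of
$\Delta V$ over this set. The integral tends to $0$ with $\eps$, because
$\Delta V=0$ almost everywhere on $\{V=0\}$. \hfill$\Box$
\vspace{.1in}

Take for $U$ the set of curves whose energy on $[0,t]^2$ is less than
$(A_m(t)+\eps)t^2$. By Lemma 4, the energy of $f\in\M$ on $|z|\le r$ is at
most $(A_m(t)+\eps+o(1))\pi r^2$. Hence $\limsup T(r,f)/r^2\le\rho_m/2$.

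Next fix $\eps$, and take $t$ so large that $D=D(\B_m,\eps,t)+2n+1$ is at
most $(\mdim\B_m+\eps)t^2$. The constant curves form a set of dimension
$2n$. So $\Y$ can be covered, with multiplicity at most $D+1$, by finitely
many open subsets of $\B_n$ of $\dist_t$-diameter less than $3\eps$.
Complete this to a finite cover of $\B_n$ by open sets of the same size
that avoid some neighborhood $U$ of $\Y$. A partition of unity gives a
$3\eps$-embedding $\Pi$ of $\B_n$ in the nerve of the cover, and $\Pi(U)$
lies in the $D$-skeleton.

Consider the map $f\mapsto(\Pi(f(\cdot+w)))_w$, where $w$ runs over the
$N^2$ points of $t(\Z+i\Z)$ in $[0,Nt)^2$. It is a $3\eps$-embedding for
$\dist_{Nt}$. By Lemma 4 it sends $\M$ into a polyhedron of dimension at
most $DN^2+o(N^2)$. Letting $N\to\infty$ and then $\eps\to0$, we obtain
$$\mdim\M\le\mdim\B_m=\frac2\pi(m+1)\rho_m.$$
\vspace{.05in}

\noindent
{\bf Example}
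\vspace{.1in}

We show that both estimates are exact by lifting elliptic curves, as in
\cite{Er,Co}. By the proof of Corollary 1 there is a non-constant curve
$h:\C\to\P^m$ with periods $\Lambda=t(\Z+i\Z)$ such that $\max\|h'\|<1$ and
$\rho(h)$ is as close to $\rho_m$ as we wish. For a homogeneous
representation $H$ of $h$, the function $\Delta\log\|H\|=2\|h'\|^2$ is
periodic. After multiplying $H$ by a zero-free entire function, we have
\begin{equation}\label{H}
\log\|H(z)\|=\frac{\rho(h)}2|z|^2+p(z),
\end{equation}
where $p$ is periodic with mean value zero. In particular,
$$\|H'\|^2/\|H\|^2=\|h'\|^2+\big|\nabla\log\|H\|\big|^2\le C(1+|z|^2);$$
here $\|H'\|$ is the Euclidean norm of the vector $H'$.

Choose a unit vector $e\in\C^{n+1}$, orthogonal to the common kernel of the
$\ell_j$, with $\ell_j(e)\ne0$ for all $j$. For $\tau>0$ the curve
$f=[H+\tau e]$ omits the $k$ hyperplanes, and
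$$\|f'\|^2\le\|h'\|^2+\tau^2\frac{\|H'\|^2}{\|H\|^4}
\le\|h'\|^2+C\tau^2(1+|z|^2)\exp(-\rho(h)|z|^2).$$
So $f\in\M$ for small $\tau$, and $T(r,f)\sim\rho(h)r^2/2$ by (\ref{H}).
This proves the first equality in Theorem 3.

For the second we use two results of \cite[\S\S2--3]{T1}. First, there are
$\delta,C>0$, depending only on $h$, with the following property. For every
$N$ there is a family of $N\Lambda$-periodic Brody curves $h_u$ in $\P^m$,
parametrized by the ball $\|u\|\le\delta$ of a real normed space of
dimension $2(m+1)N^2\deg h$, such that $h_0=h$ and
$$C^{-1}\|u-u'\|\le\sup_{\C}\dist(h_u,h_{u'})\le C\|u-u'\|.$$
Here $\deg h=\rho(h)t^2/\pi$. Second, by a lemma of Gromov, for
$\eps<\delta$ such a ball has no $\eps$-embedding in a polyhedron of
smaller dimension.

By Cauchy's estimates we can decrease $\delta$, independently of $N$, so
that $\|h_u'\|\le c<1$. All $h_u$ have the same degree on $\C/N\Lambda$, so
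$\rho(h_u)=\rho(h)$. Condition (\ref{H}) determines a representation $H_u$
of $h_u$ up to a constant of modulus $1$. Since the ball is contractible,
$H_u$ can be chosen to depend continuously on $u$.

Let $3C\eps<\delta$. For $\tau$ small enough, depending on $N$, all curves
$[H_u+\tau e]$ belong to $\M$ and are within $\eps$ of $h_u$. An
$\eps$-embedding of $(\M,\dist_{Nt})$ then gives a $3C\eps$-embedding of
the ball. Therefore
$$\frac{D(\M,\eps,Nt)}{(Nt)^2}\ge\frac{2(m+1)\deg h}{t^2}
=\frac2\pi(m+1)\rho(h).$$
Letting $N\to\infty$, and then $\rho(h)\to\rho_m$, we obtain the second
equality in Theorem 3. \hfill$\Box$

\end{document}
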